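\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\cF{{\cal F}}
\def\cD{{\cal D}}
\def\cO{{\cal O}}
\def\Sym{{\rm Sym}}
\def\rk{{\rm rk}\,}
\def\Prob{{\rm Prob}}
\begin{document}

\begin{center}
{\Large \bf Degrees of leaves and slopes of foliations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{abstract}
Let $\cF$ be a foliation of rank $r$ on a complex projective manifold, whose
Harder-Narasimhan slopes $\mu_1\geq\cdots\geq\mu_r$ with respect to a movable
curve class $\alpha$ are positive. Its leaves are known to be algebraic. We
solve Poincar\'e's problem for such foliations with the best possible
constant: a general leaf has degree at most
$(1+1/m)^m(L\cdot\alpha)^r/(\mu_1\cdots\mu_r)$ with respect to a nef divisor
$L$, where $m$ is the least rank of a quotient of $\cF$ of slope $\mu_r$.
Equality occurs for all $r$ and $m$. For the tangent sheaf this is a sharp
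extension of Fujita's bound $(-K_X)^n\leq(n+1)^n$ to Fano varieties with
unstable tangent sheaf. Using minimal rational tangents, we also obtain a
volume gap in the semistable case, and prove that Fujita's bound holds for all
Fano manifolds of Picard number 1 and dimension at most 7.
\end{abstract}

\section{Introduction}

Poincar\'e's problem asks for a bound on the degree of the leaves of an
algebraically integrable foliation in terms of numerical invariants of the
foliation. Some hypothesis is necessary. The vector fields
$p\,x\,\partial_x+q\,y\,\partial_y$, with $p>q>0$ coprime, define foliations
of the projective plane with trivial tangent sheaf and with leaves of degree
$p$.

\medskip
Let $X$ be a complex projective manifold and $\alpha$ a movable curve class.
Let $\cF\subset T_X$ be a foliation of rank $r$, and let
$\mu_1\geq\cdots\geq\mu_r$ be the slopes of its Harder-Narasimhan filtration
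with respect to $\alpha$, each repeated according to rank. Call $\cF$
{\it positive} if $\mu_r>0$. The leaves of a positive foliation are algebraic
by a theorem of Campana and P\u aun [CP], which extends work of Bogomolov and
McQuillan [BM] and of Bost [Bo]. Denote by $m$ the least rank of a non-zero
torsion-free quotient of $\cF$ of slope $\mu_r$. Our main result is the optimal
bound for the degree of these leaves.

\medskip
{\bf Theorem 3.5} {\it Let $\cF$ be a positive foliation and $L$ a nef
divisor. The Zariski closure $Z$ of the leaf through a very general point has
dimension $r$, and
$$L^r\cdot Z\;\leq\;\Big(1+\frac1m\Big)^m\,
\frac{(L\cdot\alpha)^r}{\mu_1\cdots\mu_r}.$$}

Equality is attained for every pair $1\leq m\leq r$ (Example 3.6), and the
plane foliations above show that $\mu_r>0$ cannot be weakened to $\mu_r\geq0$.
The algebraicity of the leaves is not assumed; it comes out of the proof.

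\medskip
Two lines of earlier work are close to this theorem. The algebraicity proofs in
[BM], [Bo] and [CP] estimate the growth of spaces of sections on a formal
neighborhood. Only the order of growth matters there, while we need the leading
coefficient.

The other line concerns the case $\cF=T_X$, $L=-K_X$ for a Fano manifold of
dimension $n$. Ran and Clemens used slopes of sheaves of differential operators
to bound $(-K_X)^n$, and their method gives $(2n)^n$ when $T_X$ is semistable
([RC], [De, Chapter 5]). Fujita [Fu] proved the sharp bound $(n+1)^n$ for
K\"ahler-Einstein manifolds. Lyu and Zhang [LZ] obtained it from the
semistability of $T_X$ alone, by comparing the jets of sections with slopes;
Lemma 4.3 below is a weighted form of that count. The use of the average
vanishing order goes back at least to [FW].

\medskip
A single count of jets gives Theorem 3.5 only with $(1+1/r)^r$ in place of
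$(1+1/m)^m$. We differentiate in two stages instead. The first runs along the
kernel of a quotient of rank $m$ and minimal slope. It produces a sheaf whose
Harder-Narasimhan polygon is under control. The second runs in the remaining
$m$ directions and treats the sides of that polygon separately. The outcome,
Theorem 3.1, is a non-asymptotic estimate valid for every line bundle.

\medskip
For Fano varieties we get a volume bound which allows $T_X$ to be unstable and
is attained by varieties of arbitrarily large volume (Theorem 5.2). For Fano
manifolds of Picard number 1, it is a well-known question whether
$(-K_X)^n\leq(n+1)^n$ always holds. Hwang proved this for $n=4$ in [Hw3]. For
$n\leq6$ it follows from [LZ] and the semistability of the tangent bundle
[Hw1], but semistability fails in general [Ka]. Combining slopes with the
variety of minimal rational tangents, we go one dimension further without
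knowing semistability.

\medskip
{\bf Theorem 5.4} {\it Let $X$ be a Fano manifold of Picard number 1 and
dimension $n\leq7$. Then $(-K_X)^n\leq(n+1)^n$, with equality only for
${\bf P}^n$.}

\medskip
We do not settle this last question for $n\geq8$.

\section{Slopes and minimal rational curves}

This section collects the results that we use from the literature. Throughout,
$X$ is a complex projective manifold of dimension $n$ and $\alpha\neq0$ is a
movable curve class. The degree of a torsion-free sheaf $G$ is
$\deg G=c_1(G)\cdot\alpha$. It does not depend on what happens in codimension
$\geq2$, so we freely discard closed sets of codimension $\geq2$ and treat
torsion-free sheaves as vector bundles. A foliation is a saturated subsheaf of
$T_X$ closed under the Lie bracket. We write $c_+=\max(c,0)$ and
${\bf N}=\{0,1,2,\ldots\}$, and $|a|=\sum a_i$ for $a\in{\bf N}^p$.

\medskip
{\bf Proposition 2.1 [GKP]} {\it Every torsion-free sheaf on $X$ has a
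Harder-Narasimhan filtration with respect to $\alpha$. Duals and reflexive
tensor products of semistable sheaves are semistable.}

\medskip
Symmetric powers of semistable sheaves are therefore semistable, being direct
summands of tensor powers. A trivial bundle is semistable, so its quotients have
non-negative degree.

Let $G$ have rank $p$, and let $x$ be a point where its Harder-Narasimhan
filtration is a filtration by subbundles. A basis $e_1,\ldots,e_p$ of the fiber
at $x$ is {\it adapted} if each term of the filtration is spanned by a subset of
the basis. The {\it weight} $\nu_i$ of $e_i$ is the slope of the graded piece in
which $e_i$ first appears. Let $z_1,\ldots,z_p$ be the dual basis.

\medskip
{\bf Corollary 2.2} {\it The sheaf $\Sym^jG^*$ has a finite increasing
filtration $(A_w)_{w\in{\bf R}}$ whose graded piece of index $w$ is semistable
of slope $-w$. For any adapted basis, the fiber of $A_w$ at $x$ is spanned by
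the monomials $z^a$ with $|a|=j$ and $\nu\cdot a\leq w$.}

\medskip
{\it Proof}. Take the filtration induced by the dual filtration on $G^*$. Let
$G_1,\ldots,G_s$ be the graded pieces of $G$, of slopes
$\sigma_1,\ldots,\sigma_s$. The piece of index $w$ is the direct sum of the
sheaves $\bigotimes_i\Sym^{j_i}G_i^*$ with $\sum j_i=j$ and
$\sum j_i\sigma_i=w$. $\Box$

\medskip
Now let $X$ be Fano, and fix a minimal dominating family of rational curves.
Let $d$ be its anticanonical degree.

\medskip
{\bf Proposition 2.3 ([Ko, II.3.7 and IV.2.9], [Hw2, Section 1])} {\it A
general member $\ell$ of the family misses any given closed set of codimension
$\geq2$. Its normalization $\varphi:{\bf P}^1\to X$ is an immersion, with
$$\varphi^*T_X\cong\cO(2)\oplus\cO(1)^{d-2}\oplus\cO^{n+1-d}.$$
Put $x=\varphi(0)$, and let $T^+\subset T_xX$ be the fiber of
$\cO(2)\oplus\cO(1)^{d-2}$. The tangent directions at $0$ of the small
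deformations of $\varphi$ sending $0$ to $x$ form a smooth germ
${\cal C}\subset{\bf P}(T_xX)$. Its projective tangent space at $[\varphi'(0)]$
is ${\bf P}(T^+)$.}

\medskip
The germ ${\cal C}$ is a branch of the variety of minimal rational tangents.

\medskip
{\bf Proposition 2.4 [ADK, Proposition 2.7]} {\it Suppose that a non-zero
subsheaf $\cD\subset T_X$ pulls back to an ample vector bundle on a general
member of the family. Then a dense open subset of $X$ is a projective space
bundle whose relative tangent sheaf contains $\cD$.}

\medskip
If $\cD=T_X$, or if $X$ has Picard number 1, the base of this bundle is a
point and $X\cong{\bf P}^n$. In particular, $2\leq d\leq n$ unless
$X\cong{\bf P}^n$.

\section{Sections along the leaves}

Let $\cF$ be a positive foliation, with $r$, $\mu_i$ and $m$ as in the
introduction. Denote by $Z_x$ the Zariski closure of the leaf through a regular
point $x$.

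\medskip
{\bf Theorem 3.1} {\it Let $L$ be a line bundle with $V:=H^0(X,L)\neq0$. For
$x$ in a dense Zariski open subset of $X$, the image of $V$ in $H^0(Z_x,L)$ has
dimension at most
$$\Big(1+\frac1m\Big)^m\,
\frac{(L\cdot\alpha+\deg\cF)^r}{r!\;\mu_1\cdots\mu_r}.$$}

The proof rests on three lemmas. Vector fields act on $V\otimes\cO_X$ by
differentiating the coefficients. A subsheaf is {\it $\cF$-invariant} if it is
preserved by the local sections of $\cF$.

\medskip
{\bf Lemma 3.2} {\it Let $\cD\subset\cF$ be any two foliations, where $\cD=0$
is allowed. Let $K\subset P$ be saturated subsheaves of $V\otimes\cO_X$, with
$P$ being $\cF$-invariant and $K$ being $\cD$-invariant. Then there are
saturated subsheaves $P=K^0\supset K=K^1\supset K^2\supset\cdots$ and
injections
$$K^j/K^{j+1}\longrightarrow\Sym^j(\cF/\cD)^*\otimes(P/K).$$
For large $j$, $K^j$ is the largest $\cF$-invariant subsheaf of $K$.}

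\medskip
{\it Proof}. Let $K^j$ consist of the local sections $s$ of $P$ such that
$\xi_1\cdots\xi_ls\in K$ for all $l<j$ and all local sections $\xi_i$ of $\cF$.
By the Leibniz rule it is a saturated $\cO_X$-submodule.

For $s\in K^j$, consider the class of $\xi_1\cdots\xi_js$ in $P/K$. It is
$\cO_X$-linear in $s$ and in each $\xi_i$, and symmetric in the $\xi_i$.
Indeed, $\cF$ is closed under brackets, so each error term is a multiple of a
product of fewer than $j$ sections of $\cF$ applied to $s$, and lies in $K$. If
$\xi_1\in\cD$ the class is zero, because $\xi_2\cdots\xi_js\in K$ and $K$ is
$\cD$-invariant. This defines a map from $K^j$ to the stated target, with kernel
$K^{j+1}$.

A decreasing chain of saturated subsheaves is stationary. Its limit is
$\cF$-invariant, as $\xi K^{j+1}\subset K^j$, and it contains every
$\cF$-invariant subsheaf of $K$. $\Box$

\medskip
{\bf Lemma 3.3} {\it Let $\nu_1,\ldots,\nu_p>0$, let $c\in{\bf R}$, and let
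$q\geq1$ be an integer. Then
$$\sum_{a\in{\bf N}^p}(c-\nu\cdot a)_+^q\;\leq\;\frac{q!}{(p+q)!}\cdot
\frac{(c+\nu_1+\cdots+\nu_p)_+^{p+q}}{\nu_1\cdots\nu_p}.$$}

{\it Proof}. The term of index $a$ is at most the integral of
$(c+\sum\nu_i-\nu\cdot u)_+^q$ over the cube $a+[0,1]^p$. The right side is the
integral of this function over ${\bf R}_{\geq0}^p$. $\Box$

\medskip
{\bf Lemma 3.4} {\it Let $\cD$ be a positive foliation of rank $p\geq0$, with
slopes $\nu_1,\ldots,\nu_p$. Let $K_0$ be the largest $\cD$-invariant subsheaf
of the kernel of $V\otimes\cO_X\to L$. Let $g_1\geq\cdots\geq g_R$ be the
Harder-Narasimhan slopes of $G=(V\otimes\cO_X)/K_0$, repeated according to rank.
Then, for every convex non-decreasing function
$\phi:{\bf R}\to{\bf R}_{\geq0}$,
$$\sum_{i=1}^R\phi(g_i)\;\leq\;
\sum_{a\in{\bf N}^p}\phi(L\cdot\alpha-\nu\cdot a).$$}

{\it Proof}. Apply Lemma 3.2 to the foliations $0\subset\cD$, with
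$P=V\otimes\cO_X$ and $K$ the kernel of evaluation. It gives a filtration of $G$
whose $j$-th graded piece injects into $\Sym^j\cD^*\otimes L$. Refine this by
Corollary 2.2. The piece of index $(j,w)$ then injects into a semistable sheaf of
slope $L\cdot\alpha-w$, whose rank is the number of $a\in{\bf N}^p$ with $|a|=j$
and $\nu\cdot a=w$. The induced filtration on any subsheaf of $G$ has the same
property.

List the numbers $L\cdot\alpha-\nu\cdot a$, $a\in{\bf N}^p$, as
$h_1\geq h_2\geq\cdots$. We have shown that a subsheaf of $G$ of rank $l$ has
degree at most $h_1+\cdots+h_l$. Thus
$$g_1+\cdots+g_l\leq h_1+\cdots+h_l$$
whenever $l$ is the rank of a term of the Harder-Narasimhan filtration. Between
two consecutive such ranks the left side is linear in $l$ and the right side is
concave. Hence the inequality holds for all $l\leq R$.

Let $c_i$ be the right derivative of $\phi$ at $g_i$, so that
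$c_1\geq\cdots\geq c_R\geq0$. Convexity and summation by parts give
$$\sum_{i=1}^R\big(\phi(h_i)-\phi(g_i)\big)\geq
\sum_{i=1}^Rc_i(h_i-g_i)\geq0.$$
The remaining terms $\phi(h_i)$ are non-negative. $\Box$

\medskip
{\it Proof of Theorem 3.1}. Put $\sigma=\mu_r$. Choose a torsion-free quotient
$Q=\cF/\cD$ of rank $m$ and slope $\sigma$. It is semistable, and $\cD$ has
slopes $\mu_1,\ldots,\mu_{r-m}$. The $\cO_X$-linear map $\wedge^2\cD\to Q$
induced by the bracket is zero, because all slopes of its source are at least
$2\sigma>\sigma$. So $\cD$ is a foliation, possibly zero.

Take $K_0$ and $G$ as in Lemma 3.4. Let
$$K_0\subset K_1\subset\cdots\subset K_l=V\otimes\cO_X$$
be the inverse image of the Harder-Narasimhan filtration of $G$. Write $R_i$ and
$\gamma_i$ for the rank and slope of $K_i/K_{i-1}$. Since $G$ is a quotient of a
trivial bundle, $\gamma_1>\cdots>\gamma_l\geq0$. Each $K_i$ is $\cD$-invariant.
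Indeed, for $0<i<l$ differentiation induces an $\cO_X$-linear map
$$(K_i/K_0)\otimes\cD\longrightarrow K_l/K_i.$$
All slopes of the source exceed $\gamma_i$ and all slopes of the target are less
than $\gamma_i$, so the map is zero.

Let $P_i$ be the largest $\cF$-invariant subsheaf of $K_i$. Then
$P_0\subset\cdots\subset P_l=V\otimes\cO_X$. Write $N_i$ and $\delta_i$ for the
rank and degree of $P_i/P_{i-1}$. Apply Lemma 3.2 with $P=P_i$ and
$K=P_i\cap K_{i-1}$. The largest $\cF$-invariant subsheaf of this $K$ is
$P_{i-1}$, and $P/K$ injects into $K_i/K_{i-1}$. Thus $P_i/P_{i-1}$ has a
filtration whose $j$-th piece injects into the semistable sheaf
$\Sym^jQ^*\otimes(K_i/K_{i-1})$, of slope $\gamma_i-j\sigma$. If $N_{ij}$ is the
rank of that piece, then
$$N_i=\sum_jN_{ij},\qquad\delta_i\leq\sum_jN_{ij}(\gamma_i-j\sigma),\qquad
N_{ij}\leq R_i\cdot\#\{b\in{\bf N}^m:|b|=j\}.$$
Put $E_i=\gamma_i+m\sigma>0$. By Lemma 3.3,
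$$\frac{E_i}{m}N_i+\delta_i\;\leq\;
R_i\sum_{b\in{\bf N}^m}\Big(\frac{E_i}{m}+\gamma_i-\sigma|b|\Big)_+\;\leq\;
R_i\,\frac{(1+\frac1m)^{m+1}E_i^{m+1}}{(m+1)!\,\sigma^m}.$$
Multiplying by $m/E_i$, we obtain
\begin{equation}\label{piece}
N_i+m\,\frac{\delta_i}{E_i}\;\leq\;
\Big(1+\frac1m\Big)^m\frac{R_iE_i^m}{m!\,\sigma^m}.
\end{equation}

Each tail $\delta_i+\cdots+\delta_l$ is the degree of
$(V\otimes\cO_X)/P_{i-1}$, and so is non-negative. The numbers $1/E_i$ are
positive and increase with $i$. Summation by parts therefore gives
$\sum_i\delta_i/E_i\geq0$. Next, Lemma 3.4 with $\phi(g)=(g+m\sigma)_+^m$,
followed by Lemma 3.3, gives
$$\sum_iR_iE_i^m\;\leq\;\frac{m!}{r!}\cdot
\frac{(L\cdot\alpha+m\sigma+\mu_1+\cdots+\mu_{r-m})^r}{\mu_1\cdots\mu_{r-m}}.$$
Here $m\sigma+\mu_1+\cdots+\mu_{r-m}=\deg\cF$. Summing (\ref{piece}) over $i$, we
find that $\dim V-\rk P_0=\sum N_i$ is at most the number in the theorem.

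Finally, consider the open set where $\cF$ is regular and $P_0$ is a subbundle
of $V\otimes\cO_X$. The fiber $P_0(x)\subset V$ consists of sections vanishing
at $x$. Since $P_0$ is $\cF$-invariant, this subspace is locally constant along
the leaves. Its elements therefore vanish on the germ of the leaf at $x$, hence
on $Z_x$. So the image of $V$ in $H^0(Z_x,L)$ has dimension at most
$\dim V-\rk P_0$. $\Box$

\medskip
{\bf Theorem 3.5} {\it Let $\cF$ be a positive foliation and $L$ a nef
divisor. The Zariski closure $Z$ of the leaf through a very general point has
dimension $r$, and
$$L^r\cdot Z\;\leq\;\Big(1+\frac1m\Big)^m\,
\frac{(L\cdot\alpha)^r}{\mu_1\cdots\mu_r}.$$}

{\it Proof}. First let $L$ be ample. A very general point satisfies the
conclusion of Theorem 3.1 for all multiples $kL$ with sections. For large $k$ the
map $H^0(X,kL)\to H^0(Z,kL)$ is surjective. So the Hilbert polynomial of $Z$ has
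degree at most $r$. As $Z$ contains a leaf, $\dim Z=r$, and comparing leading
coefficients gives the inequality. For nef $L$, apply this to $jL+H$ with $H$
ample and let $j\to\infty$. $\Box$

\medskip
{\bf Example 3.6} Fix $1\leq m\leq r$ and integers $k_1,\ldots,k_{r-m}\geq2$.
The weighted projective space $W={\bf P}(1^{m+1},k_1,\ldots,k_{r-m})$ contains
the total space $\pi:U\to{\bf P}^m$ of $\bigoplus\cO(k_i)$ as an open subset. Let
$X\to W$ be a resolution which is an isomorphism over $U$, and take $\cF=T_X$.
Let $\alpha$ be the class of a line in a section of $\pi$. These lines cover $U$
and stay in $U$, so $\alpha$ is movable and degrees can be computed on $U$. There
we have
$$0\longrightarrow\bigoplus\pi^*\cO(k_i)\longrightarrow T_U
\longrightarrow\pi^*T_{{\bf P}^m}\longrightarrow0.$$
The quotient is stable, as one sees by restricting a subsheaf to a general
section of $\pi$. Thus the slopes of $T_X$ are the $k_i$, together with $1+1/m$
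repeated $m$ times, and $m$ is the least rank of a quotient of minimal slope.
Let $L$ be the pull-back of $\cO_W(N)$, where $N=\prod k_i$. Then
$L\cdot\alpha=N$ and $L^r=N^r/\prod k_i$. This is equality in Theorem 3.5. Taking
the product with another manifold gives equality for foliations of any
codimension.

\section{Leading forms and minimal rational tangents}

In this section $X$ is a Fano manifold and $T_X$ is positive with respect to
$\alpha$, with slopes $\mu_1,\ldots,\mu_n$. Put
$$\lambda=-K_X\cdot\alpha=\mu_1+\cdots+\mu_n,\qquad t=\frac{n+1}{n}\lambda.$$
Let $x$ be a very general point, and let $\ell$ be a general minimal rational
curve through $x$, of degree $d$. We use the notation of Proposition 2.3.

Any two flags in a vector space are split by a common basis. So there is an
adapted basis $e_1,\ldots,e_n$ of $T_xX$ such that $e_1$ is tangent to $\ell$ and
$T^+$ is spanned by the $e_i$ with $i$ in a subset $I$. Here $1\in I$ and
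$|I|=d-1$. The weights $\nu_i$ of this basis are a permutation of the $\mu_i$.

Let $(y_0,\ldots,y_n)$ be a uniformly distributed random point of the simplex
$\{y_i\geq0,\ \sum y_i\leq1\}\subset{\bf R}^{n+1}$.

\medskip
{\bf Theorem 4.1} {\it With this notation,
$$(-K_X)^n\;\leq\;\frac{t^n}{\mu_1\cdots\mu_n}\cdot
\Prob\Big(\sum_{i\in I}\frac{y_i}{\nu_i}\leq\frac dt\Big).$$}

Fix $k\geq1$, and put $L=-kK_X$ and $V=H^0(X,L)$. Let
$W_j\subset\Sym^jT_x^*X$ be the space of degree $j$ Taylor terms of the sections
vanishing to order $\geq j$ at $x$. Order the monomials of each degree
lexicographically, so that the leading monomial of a form has the largest
possible exponent of $z_1$. Let $B\subset{\bf N}^n$ be the set of exponents of
leading monomials of non-zero elements of the $W_j$. Then $|B|=\dim V$. The next
two lemmas restrict the position of $B$.

\medskip
{\bf Lemma 4.2} {\it Every $a\in B$ satisfies $\sum_{i\in I}a_i\leq kd$.}

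\medskip
{\it Proof}. Let $s\in V$ have order $j$ at $x$ and leading form $f$. We may
assume $j>kd$. Let $\psi$ be a small deformation of $\varphi$ with $\psi(0)=x$,
and let $b$ be the order of $s$ at a general point of its image. The derivatives
of $s$ of order $b$ define a non-zero section of
$\Sym^b(\psi^*T_X^*)\otimes\psi^*L$ which vanishes at $0$ to order $\geq j-b$.
As $\psi$ is free, this bundle is a sum of line bundles of degree $\leq kd$. Hence
$b\geq j-kd$.

So every derivative of $s$ of order less than $j-kd$ vanishes along $\psi$. Taking
the lowest term at $0$, we see that the corresponding derivative of $f$ vanishes
at $\psi'(0)$. Thus $f$ has multiplicity $\geq j-kd$ along the smooth germ
${\cal C}$.

In the chart $z_1=1$, it follows that $f$ lies in the $(j-kd)$-th power of the
ideal of ${\cal C}$. That ideal has generators whose linear parts are the $z_i$
with $i\notin I$. Hence every monomial in the part of $f(1,z_2,\ldots,z_n)$ of
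lowest degree has degree $\geq j-kd$ in these variables. The leading monomial
$z^a$ of $f$ contributes to that part. So $\sum_{i\notin I}a_i\geq j-kd$, while
$|a|=j$. $\Box$

\medskip
{\bf Lemma 4.3} {\it We have $\sum_{a\in B}\nu\cdot a\leq k\lambda\,|B|$.}

\medskip
{\it Proof}. Let $M_j$ be the kernel of the map from $V\otimes\cO_X$ to the sheaf
of $(j-1)$-jets of $L$. Then $M_0=V\otimes\cO_X$, and $M_j=0$ for large $j$. The
sheaves $S_j=M_j/M_{j+1}$ inject into $\Sym^jT_X^*\otimes L$, and
$\sum\deg S_j=0$. Since $x$ is very general, all the jet maps have constant rank
near $x$. So near $x$ the sheaf $S_j$ is a subbundle, with fiber $W_j$ at $x$.

Intersect $S_j$ with the filtration $A_w\otimes L$ of Corollary 2.2, and let
$r_{jw}$ be the ranks of the graded pieces. Semistability gives
$$0=\sum_j\deg S_j\leq\sum_{j,w}r_{jw}(k\lambda-w),
\qquad\mbox{that is,}\qquad\sum_{j,w}w\,r_{jw}\leq k\lambda\,|B|.$$
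For each $j$ and $w$,
$$\sum_{w'\leq w}r_{jw'}\;\leq\;\dim\big(W_j\cap A_w(x)\big)\;\leq\;
\#\{a\in B:|a|=j,\ \nu\cdot a\leq w\}.$$
The first inequality is semicontinuity. The second holds because $A_w(x)$ is
spanned by monomials, and so contains the leading monomial of each of its
non-zero elements. Both are equalities for large $w$. Hence
$\sum_{a\in B,\,|a|=j}\nu\cdot a\leq\sum_ww\,r_{jw}$. Now sum over $j$. $\Box$

\medskip
{\it Proof of Theorem 4.1}. Let
$\Pi=\{u\in{\bf R}^n_{\geq0}:\sum_{i\in I}u_i\leq d\}$. By the two lemmas,
$$k(t-\lambda)\,|B|\;\leq\;\sum_{a\in B}(kt-\nu\cdot a)\;\leq\;
\sum_{a\in{\bf N}^n\cap k\Pi}(kt-\nu\cdot a)_+.$$
Divide by $k^{n+1}$ and let $k\to\infty$. Since $t-\lambda=t/(n+1)$, we get
$$\frac{t\,(-K_X)^n}{(n+1)!}\;\leq\;\int_\Pi(t-\nu\cdot u)_+\,du.$$
The integral is the volume of the set of $(u_0,u)$ with $u_0\geq0$, $u\in\Pi$ and
$u_0+\nu\cdot u\leq t$. Substitute $y_0=u_0/t$ and $y_i=\nu_iu_i/t$. The volume
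becomes $t^{n+1}/((n+1)!\,\mu_1\cdots\mu_n)$ times the stated probability. $\Box$

\medskip
A sum of $d-1$ of the $y_i$ is distributed as the $(d-1)$-th smallest of $n+1$
independent uniform points of $[0,1]$. Thus, for $0\leq c\leq1$,
\begin{equation}\label{beta}
\Prob\Big(\sum_{i\in I}y_i>c\Big)=
\sum_{j=0}^{d-2}\binom{n+1}{j}c^j(1-c)^{n+1-j}.
\end{equation}

\section{Applications}

When the Picard group is cyclic, for instance on a projective space, Theorem 3.5
bounds the leaves in terms of the rank alone.

\medskip
{\bf Theorem 5.1} {\it Suppose that ${\rm Pic}(X)$ is generated by an ample
divisor $H$, and let $\cF$ be a positive foliation of rank $r$. The closure $Z$
of a very general leaf satisfies $H^r\cdot Z\leq(r+1)^r$. If $\cF$ is semistable
and $\det\cF=\iota H$, then $H^r\cdot Z\leq((r+1)/\iota)^r$.}

\medskip
{\it Proof}. Scale $\alpha$ so that $H\cdot\alpha=1$. Each Harder-Narasimhan
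piece has positive integral degree, so every $\mu_i$ is at least $1/r$. In the
semistable case $\mu_i=\iota/r$. Apply Theorem 3.5, using
$(1+1/m)^m\leq(1+1/r)^r$. $\Box$

\medskip
Next we take for $\cF$ the whole tangent sheaf.

\medskip
{\bf Theorem 5.2} {\it Let $W$ be a normal projective variety of dimension $n$
with $-K_W$ nef and ${\bf Q}$-Cartier. Suppose that the slopes
$\mu_1\geq\cdots\geq\mu_n$ of $T_W$ with respect to an ample divisor $H$ are
positive. Let $m$ be the least rank of a torsion-free quotient of slope $\mu_n$.
Then
$$(-K_W)^n\;\leq\;\Big(1+\frac1m\Big)^m\,
\frac{(\mu_1+\cdots+\mu_n)^n}{\mu_1\cdots\mu_n}.$$}

{\it Proof}. Let $f:X\to W$ be a resolution and put $\alpha=(f^*H)^{n-1}$.
Exceptional divisors have degree zero, so $T_X$ has the same slopes and the same
$m$ as $T_W$. Apply Theorem 3.5 to $\cF=T_X$ and a multiple of $f^*(-K_W)$, noting
that $f^*(-K_W)\cdot\alpha=\sum\mu_i$. $\Box$

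\medskip
Equality holds for the weighted projective spaces of Example 3.6, which have
volume $(m+1+\sum k_i)^n/\prod k_i$. When $T_W$ is semistable the bound reads
$(1+1/m)^mn^n$. This is Fujita's number $(n+1)^n$ for $m=n$, and the volume
$2n^n$ of ${\bf P}^1\times{\bf P}^{n-1}$ for $m=1$.

\medskip
On a manifold, minimal rational curves give a gap below $(n+1)^n$. Li and Miao
[LM] used such curves to prove the sharper bound $2n^n$ for K-semistable Fano
manifolds other than ${\bf P}^n$. That bound fails under the weaker hypothesis
below.

\medskip
{\bf Theorem 5.3} {\it Let $X\not\cong{\bf P}^n$ be a Fano manifold whose tangent
bundle is semistable with respect to some non-zero movable class. Let $d$ be the
degree of a minimal dominating family, and put $s=n+1-d$. Then
$$(-K_X)^n\;\leq\;\Big(1-\Big(\frac{s}{s+2}\Big)^{s+2}\Big)(n+1)^n\;\leq\;
\frac{26}{27}\,(n+1)^n.$$}

{\it Proof}. We have $1\leq s\leq n-1$ by Proposition 2.4. All slopes equal
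$\lambda/n>0$. By Theorem 4.1 and (\ref{beta}),
$$\frac{(-K_X)^n}{(n+1)^n}\;\leq\;
\Prob\Big(\sum_{i\in I}y_i\leq\frac{d}{n+1}\Big)=\Prob(S\leq s+1),$$
where $S$ is binomial with $n+1$ trials and mean $s$.

Hoeffding's theorem [Ho, Theorem 4] says the following. If $S'$ is a sum of $n+1$
independent Bernoulli variables and has mean $s$, then
$\Prob(S\leq c)\leq\Prob(S'\leq c)$ for every integer $c\geq s$. Take $s+2$ of
the variables with success probability $s/(s+2)$ and the others zero, and take
$c=s+1$. This gives the first inequality. The second holds because
$(s/(s+2))^{s+2}$ increases with $s$. $\Box$

\medskip
For example, the tangent bundle of the blow-up of ${\bf P}^n$ at a point is
semistable with respect to the class of a general line. Here $d=2$ and the volume
is $(n+1)^n-(n-1)^n$, while the bound is $(n+1)^n-(n-1)^{n+1}/(n+1)$.

\medskip
Our last application makes no assumption on the tangent bundle.

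\medskip
{\bf Theorem 5.4} {\it Let $X$ be a Fano manifold of Picard number 1 and
dimension $n\leq7$. Then $(-K_X)^n\leq(n+1)^n$, with equality only for
${\bf P}^n$.}

\medskip
Take for $\alpha$ the class of a minimal rational curve $\ell$. The following
lemma uses the argument of [Hw1].

\medskip
{\bf Lemma 5.5} {\it Let $X$ be a Fano manifold of Picard number 1 with $T_X$
not semistable. Let $(n_1,d_1),\ldots,(n_s,d_s)$ be the ranks and degrees of its
Harder-Narasimhan pieces, in order of decreasing slope. Then $0<d_j<n_j$ for all
$j$, and $d_s\geq2$. A general $\ell$ is not tangent to any proper term of the
filtration.}

\medskip
{\it Proof}. Let $Q=T_X/\cD$ be the last piece. Its pull-back to a general $\ell$
is a quotient bundle of $\varphi^*T_X$, so it is nef. If $d_s=0$, then $\det Q$ is
trivial and defines a non-zero holomorphic $n_s$-form. This is impossible on a
Fano manifold. So all slopes are positive, and $\cD$ is a foliation by the slope
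argument in the proof of Theorem 3.1.

If a general $\ell$ were tangent to $\cD$, the Bott connection would make
$\varphi^*Q$ flat, contradicting $d_s>0$. This proves the last assertion. It also
gives a non-zero map $\cO(2)\to\varphi^*Q$, whence $d_s\geq2$.

Let $\cD_1$ be the first term of the filtration. As $\ell$ is not tangent to it,
$\varphi^*\cD_1$ injects into the normal bundle $\cO(1)^{d-2}\oplus\cO^{n+1-d}$.
Thus $d_1\leq n_1$, and equality forces $\varphi^*\cD_1\cong\cO(1)^{n_1}$. In that
case Proposition 2.4 gives $X\cong{\bf P}^n$, whose tangent bundle is stable. So
all slopes are less than 1. $\Box$

\medskip
{\it Proof of Theorem 5.4}. By Theorem 5.3 we may assume that $T_X$ is not
semistable. Lemma 5.5 gives $n_j\geq2$ and $n_s\geq3$. Three pieces would have
ranks $2,2,3$, and the first two would both have slope $1/2$. So there are two
pieces. The condition $d_1/n_1>d_2/n_2$ then leaves three possibilities, all with
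$n=7$. Put $\Phi=(d/7)^7/(\mu_1\cdots\mu_7)$.
$$\begin{array}{c|c|c|c|l}
 & (n_1,d_1) & (n_2,d_2) & d & \qquad\Phi\\ \hline
{\rm (a)} & (2,1) & (5,2) & 3 & 3^7\cdot5^5/(8\cdot7^7)<1.04\\
{\rm (b)} & (3,2) & (4,2) & 4 & 54\cdot4^7/7^7<1.075\\
{\rm (c)} & (4,3) & (3,2) & 5 & 32\cdot5^7/(3\cdot7^7)<1.02
\end{array}$$
Here $\lambda=d$ and $t=8d/7$. Theorem 4.1 reads
$$(-K_X)^7\leq8^7\,\Phi\,(1-\eta),\qquad
\eta=\Prob\Big(\sum_{i\in I}\frac{y_i}{\nu_i}>\frac78\Big).$$
Write $y=\sum_{i\in I}y_i$. We estimate $\eta$ by (\ref{beta}).

In case (a), all weights are at most $1/2$, so
$$\eta\geq\Prob(y>7/16)=\frac{65}{16}\Big(\frac9{16}\Big)^7>0.07.$$
In case (c), all weights are at most $3/4$. Keeping only the term $j=3$ of
(\ref{beta}), we get
$$\eta\geq\Prob(y>21/32)\geq
56\Big(\frac{21}{32}\Big)^3\Big(\frac{11}{32}\Big)^5>0.07.$$
In both cases $\Phi(1-\eta)<1.04\cdot0.93<1$.

In case (b), $|I|=3$. The last assertion of Lemma 5.5 gives $\nu_1=1/2$, and the
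other weights are at most $2/3$. With $\theta=y_1/y$ we have
$$\sum_{i\in I}\frac{y_i}{\nu_i}\geq\frac{(3+\theta)\,y}{2}.$$
The right side exceeds $7/8$ if $y>7/12$, and also if both $\theta>1/2$ and
$y>1/2$. The point $(y_i/y)_{i\in I}$ is uniformly distributed on a triangle and
is independent of $y$. In particular $\Prob(\theta>1/2)=1/4$. Therefore
$$\eta\geq\frac34\Prob(y>7/12)+\frac14\Prob(y>1/2)
=\frac34\cdot\frac{1677\cdot5^6}{12^8}+\frac14\cdot\frac{37}{256}>0.08.$$
Hence $\Phi(1-\eta)<1.075\cdot0.92<1$. In all three cases $(-K_X)^7<8^7$. $\Box$

\medskip
{\bf Remark 5.6} For $n=8$, Lemma 5.5 allows the pieces $(3,2)$ and $(5,2)$. For
this type the estimates of this paper do not give $(-K_X)^8\leq9^8$.

\bigskip
{\bf References}

\medskip
[ADK] Araujo, C., Druel, S. and Kov\'acs, S.: Cohomological characterizations of
projective spaces and hyperquadrics. Invent. Math. {\bf 174} (2008) 233--253

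[BM] Bogomolov, F. and McQuillan, M.: Rational curves on foliated varieties. In
{\it Foliation theory in algebraic geometry}, Springer, 2016, 21--51

[Bo] Bost, J.-B.: Algebraic leaves of algebraic foliations over number fields.
Publ. Math. IHES {\bf 93} (2001) 161--221

[CP] Campana, F. and P\u aun, M.: Foliations with positive slopes and birational
stability of orbifold cotangent bundles. Publ. Math. IHES {\bf 129} (2019) 1--49

[De] Debarre, O.: {\it Higher-dimensional algebraic geometry}. Springer, 2001

[Fu] Fujita, K.: Optimal bounds for the volumes of K\"ahler-Einstein Fano
manifolds. Amer. J. Math. {\bf 140} (2018) 391--414

[FW] Faltings, G. and W\"ustholz, G.: Diophantine approximations on projective
spaces. Invent. Math. {\bf 116} (1994) 109--138

[GKP] Greb, D., Kebekus, S. and Peternell, T.: Movable curves and semistable
sheaves. Int. Math. Res. Not. (2016) 536--570

[Ho] Hoeffding, W.: On the distribution of the number of successes in independent
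trials. Ann. Math. Statist. {\bf 27} (1956) 713--721

[Hw1] Hwang, J.-M.: Stability of tangent bundles of low dimensional Fano manifolds
with Picard number 1. Math. Ann. {\bf 312} (1998) 599--606

[Hw2] Hwang, J.-M.: Geometry of minimal rational curves on Fano manifolds. ICTP
Lect. Notes {\bf 6} (2001) 335--393

[Hw3] Hwang, J.-M.: On the degrees of Fano four-folds of Picard number 1. J. reine
angew. Math. {\bf 556} (2003) 225--235

[Ka] Kanemitsu, A.: Fano manifolds and stability of tangent bundles. J. reine
angew. Math. {\bf 774} (2021) 163--183

[Ko] Koll\'ar, J.: {\it Rational curves on algebraic varieties}. Springer, 1996

[LM] Li, C. and Miao, M.: On the volume of K-semistable Fano manifolds. Preprint,
2025

[LZ] Lyu, K. and Zhang, K.: Quantized volume comparison for Fano manifolds, II.
Preprint, 2026

[RC] Ran, Z. and Clemens, H.: A new method in Fano geometry. Int. Math. Res. Not.
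(2000) 527--549

\end{document}
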